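\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Hone}{Assumption H1}
\newtheorem*{Htwo}{Assumption H2}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Well-posedness of SDEs with irregular drift\\ driven by Hermite processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
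\maketitle

\begin{abstract}
We study the equation $dX_t=b(t,X_t)\,dt+dZ_t$ in $\R^d$, where $Z$ is a Hermite process of any order $q\ge2$ with Hurst index $H\in(1/2,1)$. The case $q=2$ is the Rosenblatt process. This noise is neither Gaussian nor Markov, and Girsanov's theorem is not available. We prove path-by-path uniqueness for $\beta$-H\"older drifts with $\beta>1-\frac1{2H}$, a threshold that cannot be lowered when $d\ge2$. For drifts that are only bounded and measurable, we prove weak existence and uniqueness in every dimension, and strong existence and uniqueness in dimension one. As a byproduct, Hermite processes of all orders have jointly H\"older continuous local times. The proofs combine a new local integration by parts formula with the method of Butkovsky, Dareiotis and Gerencs\'er, in which shifted stochastic sewing controls a conditional second moment and a John--Nirenberg inequality supplies the higher moments.
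\end{abstract}

\section{Introduction}

This article is about the equation
\begin{equation}\label{sde}
X_t=x+\int_0^t b(r,X_r)\,dr+Z_t,\qquad t\in[0,1],
\end{equation}
where $x\in\R^d$, the drift $b$ is bounded and Borel measurable, and the coordinates of $Z$ are independent Hermite processes of order $q$ and Hurst index $H\in(1/2,1)$. Hermite processes are the limits in the non-central limit theorem for nonlinear functions of long-range dependent Gaussian sequences \cite{DM,Taqqu}; see \cite{Tudor} for an account. For $q=1$ one obtains fractional Brownian motion (fBm). For $q\ge2$ the covariance is that of fBm, but the process is not Gaussian. We ask whether such a noise restores uniqueness when $b$ is not Lipschitz.

For Brownian noise, bounded measurable drifts are admissible by the theorems of Zvonkin \cite{Zvo} and Veretennikov \cite{Ver}. Davie \cite{Davie} showed that uniqueness then holds even for almost every fixed noise path, which is called path-by-path uniqueness. For fBm, the scalar equation was treated by Nualart and Ouknine \cite{NO}. Catellier and Gubinelli \cite{CG} proved path-by-path uniqueness in all dimensions for $b\in\C^\beta$ with
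\begin{equation}\label{beta}
\beta>1-\frac1{2H};
\end{equation}
see \cite{Le20,GG,BLM} for later developments. Hess-Childs and Rowan \cite{HR} recently showed that \eqref{beta} is sharp in the plane. Below this threshold, Butkovsky, Ling and Lucertini \cite{BLL} obtained weak uniqueness for bounded measurable drifts when $\frac12<H<\frac{\sqrt5+1}4$.

The fractional results rest on Girsanov's theorem, or on the fact that the unpredictable part of the noise is a Gaussian variable independent of the past. Neither tool is at hand for $q\ge2$. For the Rosenblatt process, different drifts can produce mutually singular laws, so Girsanov's theorem fails \cite{CKM}. Moreover, the conditional variance of an increment given the past is an unbounded random variable.

The closest results for non-Gaussian noise with memory are those of Kerchev, Nourdin, Saksman and Viitasaari \cite{KNSV} on the local time of the Rosenblatt process, and of Harang and Ling \cite{HL} on Volterra--L\'evy processes. Regularity of local times can be inserted into the deterministic uniqueness criteria of \cite{CG}. Even for fBm, however, these criteria alone require half a derivative more than \eqref{beta}. To our knowledge, it has remained open for every $q\ge2$ whether \eqref{beta} suffices, and whether any form of uniqueness holds for general bounded drifts.

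We answer both questions for all $q\ge2$ and $H\in(1/2,1)$.

First, \eqref{beta} implies strong existence and path-by-path uniqueness, simultaneously for all initial points. Together with the counterexample of \cite{HR}, this determines the critical H\"older exponent for $d\ge2$. It does not depend on $q$.

Second, \eqref{sde} is well posed in law for every bounded Borel drift. For $d=1$ it is strongly well posed, which extends Zvonkin's theorem to Hermite noise.

Finally, we construct jointly H\"older continuous local times for Hermite processes of every order.

Our starting point is the method by which Butkovsky, Dareiotis and Gerencs\'er \cite{BDG} obtained moment-independent rates for the Euler scheme with L\'evy noise. They use the shifted form \cite{Ger} of L\^e's stochastic sewing \cite{Le20}, replacing the drift by its prediction from an earlier time. They close the resulting estimate only for a conditional second moment, and they recover all other moments from a weighted version of L\^e's John--Nirenberg inequality \cite{Le22}. We apply this scheme to the derivative of the flow. Since the conditional size of the noise is unbounded, we have to stop the equation at a random time. Working in $L_2$ makes this inexpensive, because the error caused by stopping obeys the same bound as the martingale part of the sewing.

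The scheme needs a smoothing estimate that is uniform in the past, and this is the main new ingredient. Formally, $\dot Z$ is the $q$-th Wick power of a fractional Gaussian noise. We extract from that noise a family of smooth bumps with independent Gaussian amplitudes. Changing the amplitudes of bumps inside $[s,t]$ does not change the increments of $Z$ outside $[s,t]$. If the bumps have disjoint supports, then $Z_t-Z_s$ is a sum of one-variable polynomials in the amplitudes, with deterministic leading coefficients. This gives an integration by parts formula whose bound does not involve the random lower-order coefficients. Because the formula leaves the future increments fixed, it also replaces the Markov property in the proof of weak uniqueness.

Section~\ref{s:main} contains the statements and Section~\ref{s:prel} the auxiliary tools. The results on the equation and on local times are proved in Section~\ref{s:proofs}, and the integration by parts formula in the Appendix.

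\section{Main results}\label{s:main}

Fix $d\in\N$ and $H\in(1/2,1)$. We write $\|\cdot\|_\infty$ for the supremum norm and $[\cdot]_\beta$ for the $\beta$-H\"older seminorm. For a drift $b$, put
$$\|b\|_\beta:=\sup_t\big(\|b(t,\cdot)\|_\infty+[b(t,\cdot)]_\beta\big).$$
The space $\C^k_b$ consists of bounded functions with bounded continuous derivatives up to order $k$. A Borel drift is \emph{regular} if $b(t,\cdot)$ is bounded in $\C^2_b$ uniformly in $t$. The ball of radius $L$ around $0$ is $B_L$. All $\sigma$-algebras are completed, and $\E^s$ is the conditional expectation given $\F_s$ for the filtration $\mathbb F=(\F_t)_{t\in[0,1]}$ in use.

Let $q\ge2$ and set
$$a:=\frac12-\frac{1-H}q\in\Big(0,\frac12\Big),\qquad k_u(y):=(u-y)_+^{a-1}.$$
Let $W$ be a two-sided $d$-dimensional Brownian motion. Suppose that, for each $t\in[0,1]$, the path $(W_r)_{r\le t}$ is $\F_t$-measurable and $(W_u-W_t)_{u\ge t}$ is independent of $\F_t$. An \emph{$\mathbb F$-Hermite process of order $q$} is the continuous version of
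\begin{equation}\label{hermite}
Z^i_t=I^i_q\Big(c\int_0^t k_u^{\otimes q}\,du\Big),\qquad i=1,\dots,d.
\end{equation}
Here $I_q^i$ is the multiple Wiener--It\^o integral with respect to $W^i$. The kernel belongs to $L_2(\R^q)$, and $c>0$ is chosen so that $\E|Z^i_t-Z^i_s|^2=|t-s|^{2H}$; see \cite{Tudor}.

A \emph{weak solution} of \eqref{sde} is a continuous adapted process $X$ satisfying \eqref{sde} on some filtered probability space that carries an $\mathbb F$-Hermite process $Z$. It is \emph{strong} if it is adapted to the filtration generated by $Z$.

Our estimates use only two properties of the noise. We formulate them for a continuous adapted process $Z$ with $Z_0=0$. For $s<t$, let
$$\F^{\rm out}_{s,t}:=\F_s\vee\sigma(Z_u-Z_t:u\in[t,1]).$$

\begin{Hone}[local integration by parts]
There is a constant $M$ with the following property. For all $0\le s<t\le1$ there is an $\F_t$-measurable random vector $\rho_{s,t}$ such that $\E^s|\rho_{s,t}|\le M(t-s)^{-H}$ and
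\begin{equation}\label{ibp}
\E^s\,\nabla f(Z_t-Z_s)=\E^s\big[\rho_{s,t}\,f(Z_t-Z_s)\big]
\end{equation}
for every $\mathcal B(\R^d)\otimes\F^{\rm out}_{s,t}$-measurable random function $f$ that is bounded in $\C^1_b$ uniformly in $\omega$.
\end{Hone}

\begin{Htwo}[path regularity]
For every $\eta\in(0,H)$ one has $\E[Z]_\eta<\infty$, where the seminorm is taken on $[0,1]$.
\end{Htwo}

\textbf{Convention on constants.} The letter $N$ stands for finite constants that can differ between occurrences. They may depend on $d,H,q,M$ and on the parameters named in the statement being proved.

\begin{theorem}\label{t:hermite}
Let $Z$ be an $\mathbb F$-Hermite process of order $q\ge2$. Then H2 holds. On an extension of the probability space there is a filtration $(\G_t)$ with $\G_t\supset\F_t$ for which H1 holds, with $M=M(d,H,q)$.
\end{theorem}

The next three theorems therefore apply to all Hermite processes.

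\begin{theorem}\label{t:strong}
Assume H1 and H2. Let $\beta\in(1-\frac1{2H},1)$ and $\|b\|_\beta<\infty$. There is an event of probability one, determined by $Z$, on which the following holds. For every $x\in\R^d$, equation \eqref{sde} has exactly one continuous solution $X^x$, and for all $t\in[0,1]$ and $p<\infty$ the map $x\mapsto X^x_t$ belongs to $W^{1,p}_{\rm loc}$. The process $X^x$ is adapted to the filtration generated by $Z$.
\end{theorem}

\begin{theorem}\label{t:weak}
Let the noise be a Hermite process of order $q\ge2$, let $b$ be bounded and Borel measurable, and let $x\in\R^d$.
\begin{enumerate}
\item[(i)] Equation \eqref{sde} has a weak solution, and the law of $(X,Z)$ is unique.
\item[(ii)] If $d=1$, then every weak solution is strong and pathwise uniqueness holds.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:loc}
Let $d=1$ and assume H1. There is a jointly continuous random field $\mathsf L$ such that almost surely
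$$\int_0^tg(Z_r)\,dr=\int_\R g(y)\,\mathsf L_t(y)\,dy$$
for all $t\in[0,1]$ and all bounded Borel $g$. It is locally H\"older continuous of every order below $1-H$ in $t$, and of every order below $\frac{1-H}{2H}$ in $y$.
\end{theorem}

For the Rosenblatt process, jointly continuous local times were constructed in \cite{KNSV} by spectral methods.

\begin{remark}[sharpness]
Let $\beta\in(0,1/2)$. Hess-Childs and Rowan \cite[Section~1]{HR} construct a random drift on $[0,1]\times\R^2$ with $\|b\|_\beta\le2$ and the following property. For each fixed initial point and each fixed driving path in $\C^\eta$ with $\eta>\frac1{2(1-\beta)}$, the equation almost surely has more than one solution.

If $\beta<1-\frac1{2H}$, almost all Hermite paths have this regularity. By Fubini's theorem there is then a deterministic drift with $\|b\|_\beta\le2$ for which \eqref{sde} has several solutions for almost every path of $Z$. Adding coordinates with zero drift covers all $d\ge2$. Thus the threshold in Theorem~\ref{t:strong} is optimal. We do not treat the endpoint $\beta=1-\frac1{2H}$.
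\end{remark}

\section{Preliminaries}\label{s:prel}

\subsection{Weighted John--Nirenberg inequality}

We quote the following special case of \cite[Proposition~3.2]{BDG}, which builds on \cite{Le22}.

\begin{proposition}\label{p:jn}
Let the filtration be right-continuous. Let $\mathcal A$ and $\xi\ge0$ be continuous adapted processes on $[S,T]$, with each $\mathcal A_t$ integrable. Suppose that $\E^s|\mathcal A_t-\mathcal A_s|\le\xi_s$ a.s.\ for all deterministic $S\le s\le t\le T$. Then for every $p\ge1$,
$$\Big\|\sup_{r\in[S,T]}|\mathcal A_r-\mathcal A_S|\Big\|_{L_p(\Omega)}\le N(p)\Big\|\sup_{r\in[S,T]}\xi_r\Big\|_{L_p(\Omega)}.$$
\end{proposition}

\subsection{Bounds on the conditional kernels}

Let $\mu_{s,t}$ be a regular conditional distribution of $Z_t-Z_s$ given $\F_s$, and define the random operator
$$\cP_{s,t}f(y):=\int f(y+z)\,\mu_{s,t}(dz).$$

\begin{proposition}\label{p:kernel}
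Assume H1. Let $s<t$, $p\in[1,\infty]$ and $\beta\in(0,1)$. Almost surely, for all $f$,
\begin{align}
\|\nabla^k\cP_{s,t}f\|_\infty&\le N(k)(t-s)^{-(k+d/p)H}\|f\|_{L_p(\R^d)},&&k\ge0,\label{kerLp}\\
\|\nabla^k\cP_{s,t}f\|_\infty&\le N(k)(t-s)^{(\beta-k)H}[f]_\beta,&&k\ge1.\label{kerHol}
\end{align}
These bounds also hold for the filtration $(\F_{t+})$.
\end{proposition}

\begin{proof}
Divide $[s,t]$ into $k$ equal parts by points $s=u_0<\dots<u_k=t$, and let $f\in\C_c^\infty$. Apply \eqref{ibp} on $[u_0,u_1]$, then on $[u_1,u_2]$, and so on. At each step the weights already produced are measurable with respect to the past. Hence
$$\E^s\,\partial_{i_1}\cdots\partial_{i_k}f(Z_t-Z_s)=\E^s\big[\rho^{i_1}_{u_0,u_1}\cdots\rho^{i_k}_{u_{k-1},u_k}\,f(Z_t-Z_s)\big].$$
By successive conditioning, the right-hand side is at most $N(t-s)^{-kH}\|f\|_\infty$ in absolute value.

Let $f$ run through a countable dense set of test functions. We find that almost surely all distributional derivatives of $\mu_{s,t}$ are finite measures. So $\mu_{s,t}$ has a smooth density $\pi$, and
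\begin{equation}\label{dens}
\|\nabla^k\pi\|_{L_1}\le N(t-s)^{-kH},\qquad k\ge0.
\end{equation}
Since $\|g\|_\infty\le\|\partial_1\cdots\partial_dg\|_{L_1}$ for $g\in W^{d,1}$, we also have $\|\nabla^k\pi\|_\infty\le N(t-s)^{-(k+d)H}$. H\"older's inequality gives \eqref{kerLp}.

For \eqref{kerHol}, let $f_\delta$ be a mollification of $f$ at scale $\delta=(t-s)^H$. Apply \eqref{kerLp} with $p=\infty$ to $f-f_\delta$, and use $\|\nabla^kf_\delta\|_\infty\le N\delta^{\beta-k}[f]_\beta$.

Finally, the conditional law of $Z_t-Z_s$ given $\F_{s+}$ is a mixture of translates of $\mu_{(s+t)/2,\,t}$. It therefore satisfies \eqref{dens} too.
\end{proof}

\subsection{Flows of regular drifts}

For a regular drift $b$, let $X^{s,y}$ be the solution of
$$X^{s,y}_t=y+\int_s^tb(r,X^{s,y}_r)\,dr+Z_t-Z_s,\qquad t\in[s,1].$$
It is a function of the increments of $Z$ after time $s$. Its first two derivatives in $y$ are continuous, and they are bounded by deterministic constants depending on the $\C_b^2$ norm of $b$.

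Given $T\le t_1<\dots<t_m\le1$ and $f\in\C^2_b(\R^{dm})$, put
\begin{equation}\label{Phi}
\Phi_r(y):=f(X^{r,y}_{t_1},\dots,X^{r,y}_{t_m}),\qquad r\le T.
\end{equation}
Let $Y_r=Y_s+\int_s^r\alpha_v\,dv+Z_r-Z_s$ with $\alpha$ bounded and measurable. The classical Alekseev--Gr\"obner formula, applied after subtracting $Z$, gives for each $\omega$
\begin{equation}\label{AG}
\Phi_T(Y_T)-\Phi_s(Y_s)=\int_s^T\big(\alpha_r-b(r,Y_r)\big)\cdot\nabla\Phi_r(Y_r)\,dr.
\end{equation}

\section{Proof of the main results}\label{s:proofs}

\subsection{A priori bounds}\label{s:apriori}

In this subsection and the next we assume H1 and H2 and work with the filtration $(\F_{t+})$, which we again denote by $\mathbb F$. Of H1 we use only Proposition~\ref{p:kernel}.

Fix $\beta\in(1-\frac1{2H},1)$, and choose $\eta<H$ so close to $H$ that
$$\kappa:=1+(\beta-1)H>\tfrac12,\qquad \theta:=1+(\beta-2)H+\beta\eta>0.$$
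This is possible because $\theta\to2\kappa-1$ as $\eta\to H$. Let $\Xi$ be the c\`adl\`ag version of the martingale $\E^t(1+[Z]_\eta)$, and set
$$\zeta_R:=\inf\{t\in[0,1]:\Xi_t>R\},\qquad\inf\emptyset:=\infty.$$
By Doob's inequality, $\P(\zeta_R=\infty)\to1$ as $R\to\infty$.

The first lemma measures how well $\nabla b(r,X_r)$ can be predicted from an earlier time. It plays the role of the a priori estimate in \cite[Section~4.1]{BDG}.

\begin{lemma}\label{l:predict}
Let $b$ be regular with $\|b\|_\beta\le K$, and let $X=X^{s,x}$. For $s\le u<r\le1$, put
$$Y_{u,r}:=X_u+\int_u^rb(v,X_u)\,dv,\qquad G_{u,r}:=\big(\nabla\cP_{u,r}b(r,\cdot)\big)(Y_{u,r}).$$
Then, with $u'=(u+r)/2$ and $N=N(\beta,\eta,K)$,
\begin{equation}\label{Gbounds}
|G_{u,r}|\le N(r-u)^{\kappa-1},\qquad|\E^uG_{u',r}-G_{u,r}|\le N\,\Xi_u\,(r-u)^\theta.
\end{equation}
Moreover, $|G_{u,r}|\le\|\nabla b\|_\infty$, and $G_{u,r}\to\nabla b(r,X_r)$ in $L_2(\Omega)$ as $u\uparrow r$.
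\end{lemma}

\begin{proof}
The first bound is \eqref{kerHol}. Write $X_r=Y_{u,r}+Z_r-Z_u+e_{u,r}$, where
$$e_{u,r}=\int_u^r\big(b(v,X_v)-b(v,X_u)\big)\,dv,\qquad|e_{u,r}|\le N(1+[Z]_\eta)(r-u)^{1+\beta\eta}.$$
Then $G_{u,r}=\E^u\nabla b(r,Y_{u,r}+Z_r-Z_u)$. Since $\nabla b$ is bounded and Lipschitz, the last two assertions follow.

Conditioning first on $\F_{u'}$ gives
$$G_{u,r}=\E^u\big(\nabla\cP_{u',r}b(r,\cdot)\big)(Y_{u,r}+Z_{u'}-Z_u).$$
The argument here differs from $Y_{u',r}$ by $e_{u',r}-e_{u,r}$. By \eqref{kerHol} with $k=2$,
$$|\E^uG_{u',r}-G_{u,r}|\le N(r-u)^{(\beta-2)H}\,\E^u|e_{u',r}-e_{u,r}|\le N\,\Xi_u\,(r-u)^\theta.\qedhere$$
\end{proof}

\subsection{Moments of the derivative of the flow}

\begin{lemma}\label{l:jac}
Let $b$ be regular with $\|b\|_\beta\le K$, and let $p,R\ge1$. Then for all $s\in[0,1]$ and $x\in\R^d$,
$$\E\Big[\one_{\zeta_R=\infty}\sup_{t\in[s,1]}|\nabla_xX^{s,x}_t|^p\Big]\le N(\beta,\eta,K,p,R).$$
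\end{lemma}

\begin{proof}
Write $X=X^{s,x}$ and $\zeta=\zeta_R$, and let $J$ solve
$$J_t=\mathrm{Id}+\int_s^t\one_{r<\zeta}\,\nabla b(r,X_r)J_r\,dr.$$
On $\{\zeta=\infty\}$ this is $\nabla_xX^{s,x}$. Since $b$ is regular, $J$ is bounded and Lipschitz in time with deterministic constants. In particular, all norms below are finite.

Fix $s\le S_0<T_0\le1$ with $T_0-S_0\le\Delta$, where $\Delta\le1$ will be chosen later. Fix also $A\in\F_{S_0}$. Put $\|\xi\|_A:=\|\one_A\xi\|_{L_2(\Omega)}$ and
$$Q_0:=\sup_{t\in[S_0,T_0]}\|J_t\|_A,\qquad Q_1:=\sup_{S_0\le S<T\le T_0}\frac{\|J_T-J_S\|_A}{(T-S)^{1/2}}.$$

\textbf{Step 1.} We show that for $S_0\le S<T\le T_0$,
\begin{equation}\label{sew}
\|J_T-J_S\|_A\le N(T-S)^\kappa(Q_0+Q_1).
\end{equation}
For $r\in(S,T]$ and $k\ge0$, let $r_k:=r-2^{-k}(r-S)$ and $h_k:=2^{-k}(T-S)$. Then $r_0=S$, $r_{k+1}=(r_k+r)/2$, and $r-r_k\le h_k$. Define
$$g_k(r):=\one_{r_k<\zeta}\,G_{r_k,r}\,J_{r_k},\qquad w_k(r):=\one_{r_k<\zeta}\,G_{r_{k+1},r}\,J_{r_{k+1}}.$$
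We take versions of all conditional expectations that are jointly measurable in $(r,\omega)$. By Lemma~\ref{l:predict} and bounded convergence,
$$\int_S^Tg_k(r)\,dr\to J_T-J_S\quad\text{in }L_2(\Omega).$$
The first bound in \eqref{Gbounds}, together with $\kappa>1/2$, gives
\begin{equation}\label{gw}
\Big\|\int_S^Tg_0\,dr\Big\|_A\le NQ_0(T-S)^\kappa,\qquad h_k\int_S^T\|w_k(r)\|_A^2\,dr\le NQ_0^2\,h_k^{2\kappa-1}(T-S).
\end{equation}
Now decompose
$$g_{k+1}-g_k=(g_{k+1}-w_k)+(w_k-\E^{r_k}w_k)+(\E^{r_k}w_k-g_k)=:D_1+D_2+D_3.$$

The term $D_1(r)=-\one_{\zeta\le r_{k+1}}w_k(r)$ vanishes unless $r\in[\zeta,\zeta+h_k]$. By the Cauchy--Schwarz inequality,
$$\Big\|\int_S^TD_1\,dr\Big\|_A^2\le h_k\int_S^T\|w_k(r)\|_A^2\,dr.$$

The term $D_2(r)$ is $\F_r$-measurable and satisfies $\E^{r_k}D_2(r)=0$. Hence $\one_AD_2(r)$ and $\one_AD_2(r')$ are orthogonal when $|r-r'|\ge h_k$, and
$$\Big\|\int_S^TD_2\,dr\Big\|_A^2\le2h_k\int_S^T\|w_k(r)\|_A^2\,dr.$$

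Finally,
$$D_3(r)=\one_{r_k<\zeta}\Big(\E^{r_k}\big[G_{r_{k+1},r}(J_{r_{k+1}}-J_{r_k})\big]+\big(\E^{r_k}G_{r_{k+1},r}-G_{r_k,r}\big)J_{r_k}\Big).$$
On $\{r_k<\zeta\}$ we have $\Xi_{r_k}\le R$. So \eqref{Gbounds} yields
$$\|D_3(r)\|_A\le N\big(h_k^{\kappa-1/2}Q_1+R\,h_k^\theta Q_0\big).$$

Combining the three estimates with \eqref{gw}, we get
$$\Big\|\int_S^T(g_{k+1}-g_k)\,dr\Big\|_A\le N\big(2^{-k(\kappa-1/2)}+2^{-k\theta}\big)(T-S)^\kappa(Q_0+Q_1).$$
Summing over $k$ proves \eqref{sew}.

\textbf{Step 2.} We have $Q_0\le\|J_{S_0}\|_A+Q_1$. Thus \eqref{sew} implies
$$Q_1\le N\Delta^{\kappa-1/2}\big(\|J_{S_0}\|_A+2Q_1\big).$$
If $N\Delta^{\kappa-1/2}\le1/3$, then $Q_1\le\|J_{S_0}\|_A$. Since $A\in\F_{S_0}$ was arbitrary, it follows that
\begin{equation}\label{bmo}
\E^{S_0}|J_{T_0}-J_{S_0}|^2\le\Delta|J_{S_0}|^2\quad\text{a.s., whenever }0\le T_0-S_0\le\Delta.
\end{equation}

\textbf{Step 3.} By \eqref{bmo}, Proposition~\ref{p:jn} applies with $\mathcal A=J$ and $\xi=\Delta^{1/2}|J|$ on any interval $[S,T]\subset[s,1]$ of length at most $\Delta$. It gives
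$$\Big\|\sup_{r\in[S,T]}|J_r|\Big\|_{L_p(\Omega)}\le\|J_S\|_{L_p(\Omega)}+N(p)\Delta^{1/2}\Big\|\sup_{r\in[S,T]}|J_r|\Big\|_{L_p(\Omega)}.$$
Decrease $\Delta$ so that $N(p)\Delta^{1/2}\le1/2$. Then the left-hand side is at most $2\|J_S\|_{L_p(\Omega)}$. Covering $[s,1]$ by at most $\lceil1/\Delta\rceil$ such intervals finishes the proof.
\end{proof}

\subsection{Bounds for bounded drifts}

We return to the filtration for which H1 holds. The next proof follows the classical perturbation argument for Markov semigroups. It works here because \eqref{ibp} allows $f$ to depend on the future increments.

\begin{lemma}\label{l:grad}
Assume H1. Let $b$ be regular with $\|b\|_\infty\le K$, and let $\Phi$ be as in \eqref{Phi}. For $s<T$, let $V_s(y)$ be the version of $\E^s\nabla\Phi_s(y)$ obtained from a regular conditional distribution of $Z$; it is continuous in $y$. Then
$$\|V_s\|_\infty\le N(K)(T-s)^{-H}\|f\|_\infty\quad\text{a.s.}$$
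\end{lemma}

\begin{proof}
Fix $y$ and put $y_r:=y+Z_r-Z_s$. Differentiating \eqref{AG} with $\alpha=0$ with respect to $y$, we obtain
$$\nabla\Phi_s(y)=\nabla\Phi_T(y_T)+\int_s^T\nabla\big[b(r,\cdot)\cdot\nabla\Phi_r\big](y_r)\,dr.$$
The random function $\Phi_r$ depends only on the increments of $Z$ after $r$. So \eqref{ibp} applies on $[s,r]$, and
\begin{align*}
\E^s\nabla\Phi_T(y_T)&=\E^s[\rho_{s,T}\Phi_T(y_T)],\\
\E^s\nabla\big[b(r,\cdot)\cdot\nabla\Phi_r\big](y_r)&=\E^s\big[\rho_{s,r}\;b(r,y_r)\cdot V_r(y_r)\big].
\end{align*}
In the second identity we also conditioned on $\F_r$, using that $\rho_{s,r}$ and $y_r$ are $\F_r$-measurable.

For $\lambda>0$, define
$$\Theta:=\sup_{s<T}\,e^{-\lambda(T-s)}(T-s)^H\operatorname*{ess\,sup}_\omega\|V_s\|_\infty,$$
which is finite because $b$ is regular. The identities above hold simultaneously for all rational $y$, and they give
$$\Theta\le M\|f\|_\infty+MK\Theta\,\sup_{s<T}\,(T-s)^H\int_s^Te^{-\lambda(r-s)}(r-s)^{-H}(T-r)^{-H}\,dr.$$
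Splitting the integral at $(s+T)/2$ shows that the last supremum is at most $N\lambda^{H-1}$. For $\lambda$ large, depending only on $H$, $M$ and $K$, we get $\Theta\le2M\|f\|_\infty$.
\end{proof}

Call $Y$ \emph{$K$-admissible} if
$$Y_t=x+\int_0^t\alpha_r\,dr+Z_t$$
for a progressively measurable process $\alpha$ with $|\alpha|\le K$.

\begin{corollary}\label{c:compare}
Assume H1. Let $Y$ be $K$-admissible, and let $b$ be regular with $\|b\|_\infty\le K$. Let $0=t_0<t_1<\dots<t_m\le1$ and $F(Y):=f(Y_{t_1},\dots,Y_{t_m})$ with $f\in\C^2_b$. Then
\begin{equation}\label{compare}
|\E F(Y)-\E F(X^{0,x})|\le N(K)\|f\|_\infty\sum_{i=1}^m\int_{t_{i-1}}^{t_i}(t_i-r)^{-H}\,\E|\alpha_r-b(r,Y_r)|\,dr.
\end{equation}
\end{corollary}

\begin{proof}
For $r\in[t_{i-1},t_i]$, put
$$\Phi^i_r(y):=f(Y_{t_1},\dots,Y_{t_{i-1}},X^{r,y}_{t_i},\dots,X^{r,y}_{t_m}).$$
Then
$$F(Y)-F(X^{0,x})=\sum_{i=1}^m\big(\Phi^i_{t_i}(Y_{t_i})-\Phi^i_{t_{i-1}}(Y_{t_{i-1}})\big).$$
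Apply \eqref{AG} to each summand, and condition the integrand on $\F_r$. Lemma~\ref{l:grad} with $T=t_i$ holds for each fixed value of the first $i-1$ arguments of $f$. By continuity it holds for all such values at once. These arguments and $Y_r$ are $\F_r$-measurable, so
$$|\E^r\nabla\Phi^i_r(Y_r)|\le N(t_i-r)^{-H}\|f\|_\infty.$$
This proves \eqref{compare}.
\end{proof}

\begin{lemma}\label{l:krylov}
Assume H1, and let $\frac{Hd}{1-H}<p<\infty$. If $Y$ is $K$-admissible, then for every Borel function $g$ and $t\in(0,1]$,
$$\E|g(Y_t)|\le N(K,p)\,t^{-Hd/p}\|g\|_{L_p(\R^d)}.$$
\end{lemma}

\begin{proof}
For $g\in\C^\infty_c$ we have
$$g(Y_t)=g(x+Z_t)+\int_0^t\alpha_r\cdot\nabla g(Y_r+Z_t-Z_r)\,dr.$$
Condition the integrand on $\F_r$ and use \eqref{kerLp}. This gives
$$|\E g(Y_t)|\le N\|g\|_{L_p}\Big(t^{-Hd/p}+K\int_0^t(t-r)^{-H-Hd/p}\,dr\Big),$$
and the integral converges by the choice of $p$. By duality, $Y_t$ has a density whose $L_{p/(p-1)}$ norm is at most $Nt^{-Hd/p}$. The claim follows.
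\end{proof}

\subsection{Main proofs}

Let $b_n$ be the mollification of $b$ in space at scale $2^{-n}$. This is a regular drift, and we denote its flow by $X^{n,s,y}$.

\begin{proof}[Proof of Theorem~\ref{t:strong}]
We telescope along a flow, as in Shaposhnikov's proof \cite{Sh} of Davie's theorem. Put $K=\|b\|_\beta$. Then $\|b_n\|_\beta\le K$ and $\|b_n-b\|_\infty\le N2^{-n\beta}$.

\textbf{Step 1.} Fix $p>d$ so large that
\begin{equation}\label{pchoice}
1+2/p<(1+\beta)(1-d/p).
\end{equation}
For $L\in\N$ and $s_i:=i2^{-n}$, $0\le i\le2^n$, define
$$\Lambda_{n,i}(L):=\Big(\int_{B_L}\sup_{t\in[s_i,1]}|\nabla_yX^{n,s_i,y}_t|^p\,dy\Big)^{1/p}.$$
By Lemma~\ref{l:jac}, for all $R$ and $L$,
$$\E\Big[\one_{\zeta_R=\infty}\sum_{n\ge1}2^{-2n}\sum_{i=0}^{2^n}\Lambda_{n,i}(L)^p\Big]<\infty.$$
Letting $R\to\infty$, we see that the double sum is finite for all $L$ on an event $\Omega_0$ of probability one. This event is determined by $Z$.

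By Morrey's inequality, for $\omega\in\Omega_0$ there are constants $C=C(\omega,L)$ such that
\begin{equation}\label{morrey}
|X^{n,s_i,y}_t-X^{n,s_i,y'}_t|\le C\,2^{2n/p}|y-y'|^{1-d/p}
\end{equation}
for all $n$ and $i$, all $t\in[s_i,1]$, and all $y,y'\in B_L$.

\textbf{Step 2.} Fix $\omega\in\Omega_0$ and $x\in\R^d$. Carath\'eodory's theorem provides a continuous solution of \eqref{sde}. Let $Y$ be any such solution, and put $Y^i:=X^{n,s_i,Y_{s_i}}$. All these paths stay in $B_L$ if $L>|x|+K+\|Z\|_\infty$.

On $[s_i,s_{i+1}]$ we have $|Y-Y^i|\le2K2^{-n}$. Inserting this bound into the equations gives
\begin{equation}\label{local}
\sup_{t\in[s_i,s_{i+1}]}|Y_t-Y^i_t|\le2^{-n}\big(\|b-b_n\|_\infty+K(2K2^{-n})^\beta\big)\le N2^{-n(1+\beta)}.
\end{equation}
After time $s_{i+1}$, both $Y^i$ and $Y^{i+1}$ are trajectories of the flow of $b_n$. They start from $Y^i_{s_{i+1}}$ and $Y_{s_{i+1}}$ respectively. For $t\in[s_j,s_{j+1}]$, \eqref{morrey} and \eqref{local} therefore yield
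$$|Y_t-X^{n,0,x}_t|\le|Y_t-Y^j_t|+\sum_{i<j}|Y^{i+1}_t-Y^i_t|\le C\,2^{n(1+2/p)}\,2^{-n(1+\beta)(1-d/p)}.$$
By \eqref{pchoice} the right-hand side tends to zero. Hence every solution equals $\lim_nX^{n,0,x}$, and the convergence is locally uniform in $x$. This proves uniqueness and adaptedness.

\textbf{Step 3.} Lemma~\ref{l:jac} and Fatou's lemma show that almost surely $\liminf_n\Lambda_{n,0}(L)<\infty$ for all $L$ and all integer exponents $p>d$. On this event, weak compactness in $W^{1,p}(B_L)$ gives the Sobolev regularity of the limit for every $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:weak}]
Put $K=\|b\|_\infty$ and $X^n:=X^{n,0,x}$. Whenever a space with an $\mathbb F$-Hermite process is given, we enlarge its filtration by Theorem~\ref{t:hermite}, so that H1 holds with $M=M(d,H,q)$. Admissible processes remain admissible.

Fix $p$ as in Lemma~\ref{l:krylov}. Every $K$-admissible $Y$ on every such space satisfies
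\begin{equation}\label{epsn}
\E|(b-b_n)(r,Y_r)|\le\eps_n(r),\qquad r\in(0,1],
\end{equation}
where
$$\eps_n(r):=2K\wedge\inf_{L\in\N}\Big(Nr^{-Hd/p}\|(b-b_n)(r,\cdot)\|_{L_p(B_L)}+2K\,\P(|x|+K+|Z_r|\ge L)\Big).$$
The functions $\eps_n$ are uniformly bounded and tend to zero pointwise.

\textbf{Step 1: uniqueness in law.} Let $X$ be a weak solution. Apply \eqref{compare} with $Y=X$ and the drift $b_n$. By \eqref{epsn} and dominated convergence,
$$\E F(X)=\lim_{n\to\infty}\E F(X^n).$$
The right-hand side depends only on the law of $Z$, so the law of $X$ is unique. By \eqref{sde}, $Z$ is a fixed measurable function of $X$. Hence the law of $(X,Z)$ is unique as well.

\textbf{Step 2: existence.} The processes $X^n-Z$ are $K$-Lipschitz, so the laws of $(X^n,Z,W)$ are tight. Let $(X,Z,W)$ be a limit in law along a subsequence, and let $\F_t$ be generated by $X|_{[0,t]}$ and $W|_{(-\infty,t]}$.

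The law of $(Z,W)$ does not change along the sequence, and independence is preserved under weak limits. So $Z$ is an $\mathbb F$-Hermite process, and $X$ is $K$-admissible. For a bounded drift $v$, put
$$\Psi_v(X,Z):=1\wedge\sup_{t\le1}\Big|X_t-x-Z_t-\int_0^tv(r,X_r)\,dr\Big|.$$
By \eqref{epsn}, $\E\Psi_{b_m}(X^n,Z)\le\int_0^1(\eps_m+\eps_n)\,dr$. The functional $\Psi_{b_m}$ is bounded and continuous, so $\E\Psi_{b_m}(X,Z)\le\int_0^1\eps_m\,dr$. Applying \eqref{epsn} to $X$, we conclude that
$$\E\Psi_b(X,Z)\le2\int_0^1\eps_m\,dr\to0.$$
Thus $X$ solves \eqref{sde}, and (i) is proved.

\textbf{Step 3: $d=1$.} We use the classical device of taking the maximum and minimum of two solutions. Let $X$ be a weak solution, and put $Y^+:=X\vee X^n$ and $Y^-:=X\wedge X^n$.

Both processes are $K$-admissible. For almost every $r$, the drift $\alpha^\pm_r$ of $Y^\pm$ equals either $b(r,Y_r^\pm)$ or $b_n(r,Y_r^\pm)$. Hence
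$$|\alpha_r^\pm-b_n(r,Y_r^\pm)|\le|(b-b_n)(r,Y_r^\pm)|.$$
Apply \eqref{compare} to $Y^+$ and $Y^-$ with $m=1$ and $f=\arctan$. We get
$$\E|\arctan X_t-\arctan X^n_t|=\E\arctan Y^+_t-\E\arctan Y^-_t\le N\int_0^t(t-r)^{-H}\eps_n(r)\,dr\to0.$$
So $X_t$ is the limit in probability of $X^n_t$, which is a fixed function of $Z|_{[0,t]}$. Therefore $X$ is strong, and two solutions driven by the same $Z$ coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:loc}]
We work with the filtration $(\F_{t+})$. Take a smooth probability density $\phi$ supported in $[-1,1]$, and put
$$\phi_{y,\eps}(z):=\eps^{-1}\phi\big((z-y)/\eps\big),\qquad\mathsf L^\eps_t(y):=\int_0^t\phi_{y,\eps}(Z_r)\,dr.$$
Let $f:=\phi_{y,\eps}-\phi_{y',\eps'}$ and $\delta:=|y-y'|+\eps+\eps'$. Then $\|f\|_{L_1}\le2$, and $f$ is the derivative of a function whose $L_1$ norm is at most $\delta$. By \eqref{kerLp},
$$\|\cP_{r,r+u}f\|_\infty\le N\min(u^{-H},\delta u^{-2H}).$$
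Since $1/2<H<1$, the integral of this bound over $u>0$ is $N\delta^{(1-H)/H}$. Therefore
\begin{align*}
\E^s\Big|\int_s^tf(Z_r)\,dr\Big|^2&=2\int_s^t\!\int_r^t\E^s\big[f(Z_r)\,\cP_{r,r'}f(Z_r)\big]\,dr'\,dr\\
&\le N\delta^{\frac{1-H}H}\int_s^t\E^s|f(Z_r)|\,dr\le N\delta^{\frac{1-H}H}.
\end{align*}
Also, $\E^s|\mathsf L^\eps_t(y)-\mathsf L^\eps_s(y)|\le N(t-s)^{1-H}$ by \eqref{kerLp}. Proposition~\ref{p:jn} with constant $\xi$ now gives, for every $p\ge1$,
$$\Big\|\sup_t|\mathsf L^\eps_t(y)-\mathsf L^{\eps'}_t(y')|\Big\|_{L_p(\Omega)}\le N\delta^{\frac{1-H}{2H}},\qquad\|\mathsf L^\eps_t(y)-\mathsf L^\eps_s(y)\|_{L_p(\Omega)}\le N(t-s)^{1-H}.$$
Thus $\mathsf L^\eps_t(y)$ converges in $L_p(\Omega)$ as $\eps\to0$, uniformly in $(t,y)$. Kolmogorov's criterion gives a version $\mathsf L$ of the limit with the stated regularity.

For $g\in\C_c(\R)$ we have $\int g(y)\mathsf L^\eps_t(y)\,dy\to\int_0^tg(Z_r)\,dr$. This proves the occupation formula for a countable dense set of such $g$ and for rational $t$. Continuity and a monotone class argument extend it to all $t$ and all bounded Borel $g$.
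\end{proof}

\appendix
\section{Proof of the integration by parts formula}

We start with a finite-dimensional statement. The weight below is the usual one from Malliavin calculus. What matters is that its bound does not involve the lower-order coefficients.

\begin{lemma}\label{l:poly}
Let $q\ge2$, and let $p_1,\dots,p_{q+1}$ be real polynomials of degree $q$ with leading coefficient $\lambda>0$. Let $\gamma$ be a standard Gaussian vector in $\R^{q+1}$. Put
$$P:=\sum_jp_j(\gamma_j),\qquad v_j:=\frac{p_j'(\gamma_j)}{\sum_lp_l'(\gamma_l)^2},\qquad\rho:=\sum_j\big(\gamma_jv_j-\partial_jv_j\big),$$
where $\partial_j=\partial/\partial\gamma_j$. Then $\E|\rho|\le N(q)/\lambda$, and $\E f'(P)=\E[\rho f(P)]$ for all $f\in\C^1_b(\R)$.
\end{lemma}

\begin{proof}
By scaling we may take $\lambda=1$. If $|p_l'(y)|\le\eps$, then $y$ lies within $\eps^{1/(q-1)}$ of one of the $q-1$ complex roots of $p_l'$. Hence
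$$\P(|p_l'(\gamma_l)|\le\eps)\le N\eps^{1/(q-1)}.$$
Let $R_j^2:=\sum_{l\ne j}p_l'(\gamma_l)^2$. This sum has $q$ independent terms, so $\P(R_j\le\eps)\le N\eps^{q/(q-1)}$. Consequently $\E R_j^{-1}\le N$.

Now fix $(\gamma_l)_{l\ne j}$ with $R_j>0$. Then $v_j=g(p_j'(\gamma_j))$ with $g(z)=z/(z^2+R_j^2)$. The function $g$ is bounded by $1/(2R_j)$ and has total variation $2/R_j$ on $\R$. The polynomial $p_j'$ takes each value at most $q-1$ times, so
$$\int_\R|\partial_jv_j|\,d\gamma_j\le\frac{2(q-1)}{R_j}.$$
The Gaussian density is bounded by one, and therefore $\E|\gamma_jv_j-\partial_jv_j|\le N\,\E R_j^{-1}\le N$.

Integrating by parts in $\gamma_j$ gives
$$\E\big[v_j\,p_j'(\gamma_j)f'(P)\big]=\E\big[(\gamma_jv_j-\partial_jv_j)f(P)\big].$$
It remains to sum over $j$ and use $\sum_jv_jp_j'(\gamma_j)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hermite}]
Moments are equivalent within a Wiener chaos, so $\|Z_t-Z_s\|_{L_p(\Omega)}\le N(p)|t-s|^H$ for all $p$. Kolmogorov's criterion gives H2. We turn to H1.

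\textbf{Step 1: the bumps.} Fix nonnegative functions $\psi_1,\dots,\psi_{q+1}\in\C_c^\infty((0,1))$ with disjoint supports and $\int\psi_j^q=1$. Let $\eps>0$. For a dyadic interval $I=[l,l+|I|]\subset[0,1]$, put
$$\psi_{I,j}(u):=\eps|I|^{a-1/2}\,\psi_j\Big(\frac{u-l}{|I|}\Big).$$
By the definition of $a$,
\begin{equation}\label{lead}
\int\psi_{I,j}^q=\eps^q|I|^H.
\end{equation}
Let $D^a$ be the left-sided Liouville fractional derivative,
$$D^a\psi(y)=\frac1{\Gamma(1-a)}\int_{-\infty}^y(y-u)^{-a}\psi'(u)\,du.$$
On $\C_c^\infty$ it is the Fourier multiplier $(i\xi)^a$, and it is inverted by the fractional integral of order $a$; see \cite{SKM}. Hence $h_{I,j}:=\Gamma(a)^{-1}D^a\psi_{I,j}$ belongs to $L_2(\R)$, vanishes to the left of $I$, and satisfies
\begin{equation}\label{Kh}
\int k_u(y)\,h_{I,j}(y)\,dy=\psi_{I,j}(u),\qquad u\in\R.
\end{equation}

We claim that, for small $\eps=\eps(H,q)$, the map $U\colon z\mapsto\sum z_{I,j}h_{I,j}$ is a contraction from $\ell_2$ to $L_2(\R)$. This is a standard almost orthogonality estimate. Let $z$ be finitely supported, let $z^{(n)}$ be its part with $|I|=2^{-n}$, and put $u_n:=\sum z^{(n)}_{I,j}\psi_{I,j}$. The summands have disjoint supports, so
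$$\|u_n\|_{L_2}\le N\eps2^{-na}|z^{(n)}|,\qquad\|u_n'\|_{L_2}\le N\eps2^{n(1-a)}|z^{(n)}|.$$
Since $2a<1$, interpolation gives $\|u_n\|_{\dot H^{2a}}\le N\eps2^{na}|z^{(n)}|$. For $n\le n'$, Plancherel's theorem then yields
$$|\langle D^au_n,D^au_{n'}\rangle|\le\|u_n\|_{\dot H^{2a}}\|u_{n'}\|_{L_2}\le N\eps^22^{-a(n'-n)}|z^{(n)}|\,|z^{(n')}|.$$
Summing over $n$ and $n'$ gives $\|Uz\|_{L_2}^2\le N\eps^2|z|^2$, which proves the claim.

\textbf{Step 2: the filtration.} Extend the probability space by independent standard Gaussian variables $\tilde\gamma^i_{I,j}$, independent of $\F_1$ and $W$. For each coordinate $i$, define an isonormal process on $\mathfrak H:=L_2(\R)\oplus\ell_2$ by
$$\mathbf W^i(g,z):=\int g\,dW^i+\sum z_{I,j}\tilde\gamma^i_{I,j}.$$
Let $(\delta_{I,j})$ be the canonical basis of $\ell_2$. The vectors
$$e_{I,j}:=\big(h_{I,j},\,(1-U^*U)^{1/2}\delta_{I,j}\big)$$
are orthonormal in $\mathfrak H$. Put
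$$\gamma^i_{I,j}:=\mathbf W^i(e_{I,j}),\qquad\G_t:=\F_t\vee\sigma\big(\gamma^i_{I,j}:I\subset[0,t],\ \text{all }i,j\big).$$

Fix $s<t$ and a coordinate $i$. Choose a dyadic interval $I\subset[s,t]$ with $|I|\ge(t-s)/4$, and write $\gamma=(\gamma^i_{I,j})_{j\le q+1}$. Let $\mathcal R$ be the $\sigma$-algebra generated by $\F_s$, by the processes $\mathbf W^{i'}$ with $i'\ne i$, and by the variables $\mathbf W^i(e)$ with $e$ orthogonal to $e_{I,1},\dots,e_{I,q+1}$. By orthonormality, $\G_s\subset\mathcal R$.

The vector $\gamma$ is independent of $\mathcal R$. Indeed, the $e_{I,j}$ lie in $\mathfrak H_+:=L_2((s,\infty))\oplus\ell_2$. The restrictions of $\mathbf W^1,\dots,\mathbf W^d$ to $\mathfrak H_+$ are jointly independent of $\F_s$, and their restrictions to $\mathfrak H_+^\perp$ are $\F_s$-measurable. Within $\mathfrak H_+$, the independence follows from orthogonality.

\textbf{Step 3: polynomial structure.} For $v<u$, the increment $Z^i_u-Z^i_v$ belongs to the $q$-th chaos of $\mathbf W^i$. It is therefore a polynomial in $\gamma$ of degree at most $q$ with $\mathcal R$-measurable coefficients. Its partial derivatives in $\gamma$ are the Malliavin derivatives in the directions $e_{I,j}$, and these are obtained by contracting the kernel with $h_{I,j}$; see \cite[Section~1.2]{Nualart}. By \eqref{hermite} and \eqref{Kh}, for $1\le n\le q$,
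\begin{equation}\label{deriv}
\partial_{j_1}\cdots\partial_{j_n}(Z^i_u-Z^i_v)=\frac{q!}{(q-n)!}\,I^i_{q-n}\Big(c\int_v^u\psi_{I,j_1}(w)\cdots\psi_{I,j_n}(w)\,k_w^{\otimes(q-n)}\,dw\Big).
\end{equation}
Fubini's theorem applies in the contraction because the kernel in \eqref{hermite} is nonnegative and square integrable. Formula \eqref{deriv} has three consequences.
\begin{enumerate}
\item[(a)] For $v=t$, all first derivatives vanish, since the bumps are supported in $I$. Thus $Z^i_u-Z^i_t$ is $\mathcal R$-measurable for $u\ge t$. The other coordinates of $Z$ are $\mathcal R$-measurable as well. Hence $\G^{\rm out}_{s,t}\subset\mathcal R$.
\item[(b)] For $(v,u)=(s,t)$, all mixed derivatives vanish, since the bumps have disjoint supports. Thus
$$Z^i_t-Z^i_s=\sum_{j=1}^{q+1}p_j(\gamma_j),$$
where the polynomials $p_j$ have $\mathcal R$-measurable coefficients. By \eqref{deriv} with $n=q$ and \eqref{lead}, each $p_j$ has degree $q$ and leading coefficient $\lambda=c\eps^q|I|^H$.
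\item[(c)] The random variables $p_j'(\gamma_j)$ and $p_j''(\gamma_j)$ are $\F_t$-measurable, since the kernels in \eqref{deriv} with $u=t$ are supported in $(-\infty,t]^{q-n}$.
\end{enumerate}

\textbf{Step 4: conclusion.} Apply Lemma~\ref{l:poly} conditionally on $\mathcal R$ to the polynomials in (b), and denote the resulting weight by $\rho^i_{s,t}$. It is a function of the variables $\gamma_j$, $p_j'(\gamma_j)$ and $p_j''(\gamma_j)$. By (c) it is $\G_t$-measurable. Moreover,
$$\E\big[|\rho^i_{s,t}|\,\big|\,\mathcal R\big]\le N\lambda^{-1}\le N(t-s)^{-H}.$$
Let $f$ be a random function as in H1. By (a), conditioning on $\mathcal R$ freezes $f$ and the other coordinates of $Z_t-Z_s$. Hence
$$\E\big[\partial_if(Z_t-Z_s)\,\big|\,\mathcal R\big]=\E\big[\rho^i_{s,t}\,f(Z_t-Z_s)\,\big|\,\mathcal R\big].$$
Conditioning on $\G_s\subset\mathcal R$ gives H1 with $\rho_{s,t}=(\rho^1_{s,t},\dots,\rho^d_{s,t})$.
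\end{proof}

\end{document}
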